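\documentclass[english,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1.4in,bottom=1.4in,left=1in,right=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\hh}{\hat h}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Height gaps over large extensions of function fields]{Height gaps for abelian varieties over large extensions of complex function fields}
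\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety without isotrivial factor over the function field $K$ of a complex curve. We prove that $A$ has only finitely many points of small N\'eron--Tate height over any Galois extension of $K$ whose group satisfies a nontrivial law. No condition is imposed on the ramification. This gives the geometric analogue of the theorem of Baker and Silverman on the maximal abelian extension, and extends it to solvable extensions of any finite derived length and to extensions of bounded exponent. The same conclusion holds in finitely ramified towers whose monodromy group has no free subgroup, such as the tower of iterated preimages under a post-critically finite map. The proof plays the monodromy of $A$ against a curvature inequality for the Hodge norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

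Amoroso and Dvornicich \cite{AD} discovered that the Weil height on the maximal abelian extension of $\mathbb Q$ takes no positive value below an absolute constant. Bombieri and Zannier \cite{BZ} named this phenomenon the Bogomolov property. It has since been established for many other infinite extensions of number fields, see for instance \cite{ADZ,Hab}. For abelian varieties the basic result is the following.

\begin{thm}[Baker--Silverman \cite{BS}]\label{thm:BS}
Let $A$ be an abelian variety over a number field $F$, and let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle. There is $\delta>0$ such that $\hh(P)\ge\delta$ for every non-torsion point $P\in A(F^{\rm ab})$.
\end{thm}

This paper is about the geometric counterpart of this theorem. Let $K$ be the function field of a smooth projective complex curve $\bar B$, and let $A$ be an abelian variety over $K$. Let $\hh:A(\bar K)\to\R_{\ge0}$ be the N\'eron--Tate height of a symmetric ample line bundle, normalized so as not to depend on the field of definition of the point. We say that $A$ has \emph{no isotrivial factor} if no nonzero abelian subvariety of $A_{\bar K}$ is isogenous to an abelian variety defined over $\C$.

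\begin{defi}
The abelian variety $A$ has the \emph{strong Bogomolov property} over an algebraic extension $L$ of $K$ if the set $\{P\in A(L):\hh(P)<\delta\}$ is finite for some $\delta>0$.
\end{defi}

Equivalently, $A(L)_{\rm tors}$ is finite and the height is bounded away from zero on the other points.

\begin{ques}\label{q}
Suppose that $A$ has no isotrivial factor. Does it have the strong Bogomolov property over $K^{\rm ab}$? Does it have it over the iterated abelian closures $(K^{\rm ab})^{\rm ab}$, and so on?
\end{ques}

The arithmetic proofs rest on congruences coming from Frobenius elements and from wild ramification. Neither is available over $\C$. On the geometric side, the case of a finite extension $L$ follows from the Lang--N\'eron theorem, and Looper and Yap \cite{LY} have obtained bounds for small points over a fixed function field which are uniform in $A$. The geometric Bogomolov conjecture, proved in characteristic zero in \cite{GH,CGHX}, describes the subvarieties containing many small points, but does not restrict the fields over which these points are defined. The closest result known to us is the recent preprint \cite{MW}. It shows that the points of $A$ over an unramified abelian tower are all defined at a finite level, which implies the strong Bogomolov property over that tower.

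No such stabilization can hold over $K^{\rm ab}$. On an elliptic curve in Weierstrass form, the points with constant abscissa form an uncountable subset of $A(K^{\rm ab})$ of bounded height.

\subsection{Galois groups satisfying a law}
A group $G$ \emph{satisfies a law} if there is a nontrivial element $w$ of a free group such that $w(g_1,\dots,g_n)=1$ for all $g_i\in G$. Examples are abelian groups, solvable groups of finite derived length and groups of finite exponent. Our main theorem answers both parts of Question~\ref{q}.

\begin{thmx}[Strong Bogomolov property]\label{thm:A}
Let $A$ be an abelian variety over $K$ with no isotrivial factor. Let $L/K$ be a Galois extension such that $\Gal(L/K)$ satisfies a law. Then $A$ has the strong Bogomolov property over $L$.
\end{thmx}

The hypothesis on $A$ is necessary, and ``solvable'' cannot be weakened to ``pro-solvable''; see Remark~\ref{rmk:sharp}.

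\begin{corx}\label{cor:B}
Let $A$ and $L$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item For each $d\ge1$ there is $\delta>0$ such that only finitely many $P\in A(\bar K)$ satisfy $[L(P):L]\le d$ and $\hh(P)<\delta$.
\item The group $A(L)$ is the direct sum of a finite group and a free abelian group.
\end{enumerate}
\end{corx}

\begin{proof}
The compositum $L_d$ of all extensions of $L$ of degree at most $d$ is Galois over $K$, and $\Gal(L_d/L)$ has exponent dividing $d!$. If $w$ is a law for $\Gal(L/K)$, then $w^{d!}$ is a law for $\Gal(L_d/K)$. Theorem~\ref{thm:A} applied to $L_d$ gives (1).

By Theorem~\ref{thm:A}, the torsion of $A(L)$ is finite and $\hh^{1/2}$ is a discrete norm on $A(L)/A(L)_{\rm tors}$. An abelian group with a discrete norm is free by \cite{Ste}. This gives (2).
\end{proof}

\subsection{Towers without free subgroups}
Let $M/K$ be a Galois extension which is unramified over a nonempty Zariski open set $B\subset\bar B$. Its \emph{monodromy group} is the image of the topological fundamental group $\pi_1(B)$ in $\Gal(M/K)$. It does not change when $B$ is shrunk. Theorem~\ref{thm:A} is the case $M=K$ of the following statement.

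\begin{thmx}\label{thm:C}
Let $A$ be an abelian variety over $K$ with no isotrivial factor, and let $M\subset L$ be Galois extensions of $K$. Assume that
\begin{enumerate}
\item $M/K$ is unramified outside a finite set, and its monodromy group contains no non-abelian free group;
\item $\Gal(L/M)$ satisfies a law.
\end{enumerate}
Then $A$ has the strong Bogomolov property over $L$.
\end{thmx}

Every amenable monodromy group is allowed in (1). So is the iterated monodromy group of a post-critically finite rational map, since Nekrashevych proved that such a group is contracting \cite{Nek05} and that contracting groups have no non-abelian free subgroups \cite{Nek10}. We obtain:

\begin{corx}\label{cor:D}
Let $f\in\C(x)$ be post-critically finite of degree at least $2$. Let $M$ be the extension of $\C(t)$ generated by the solutions of $f^{\circ n}(x)=t$ for all $n$. Every abelian variety over $\C(t)$ with no isotrivial factor has the strong Bogomolov property over $M$, and over $M^{\rm ab}$.
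\end{corx}

\subsection{Outline}
A point of $A(\bar K)$ is a multisection of an abelian scheme, and its height is the mean energy of its sheets in Betti coordinates. The idea of combining this fact with the action of the monodromy on a fiber comes from the work on the geometric Bogomolov conjecture \cite{GH,CGHX}. We recall what we need in Section~\ref{sec:rec}.

In Section~\ref{sec:mon} we use the law to produce loops along which every sheet closes up, although the monodromy of $A$ along them fixes no line. It follows that most sheets of a fixed multiple of a small point stay near the zero section. In Section~\ref{sec:curv} we integrate a curvature inequality for the logarithm of the distance to the zero section. The main work is at the degenerate fibers. The conclusion is that the \emph{direction} in which a sheet leaves the zero section is almost parallel. In Section~\ref{sec:end} the same loops show that this is impossible.

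\subsection{Notation}
We put $\ddc=\sqrt{-1}\,\partial\bar\partial$. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ which does not depend on the point of $A(\bar K)$ under consideration. For a finite, possibly ramified, covering $B'\to B$ of degree $D$ and a function $\varphi$ on $B'$, we write
\[
\av{\varphi}(b)=\frac1D\sum_{b'\mapsto b}\varphi(b').
\]
This is defined outside the branch points.

\section{Recollections on abelian schemes}\label{sec:rec}

\subsection{Reductions}
The hypotheses of Theorem~\ref{thm:C} are preserved if we replace $K$, $M$ and $L$ by their composita with a finite extension of $K$, because the groups in (1) and (2) are replaced by subgroups. The conclusion does not depend on the ample line bundle, and it is invariant under isogeny. We may therefore assume that $A$ is principally polarized of dimension $g\ge1$ and has unipotent local monodromy at every point of $\bar B$.

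Choose an affine open set $B\subset\bar B$ over which $M$ is unramified and $A$ extends to a principally polarized abelian scheme $\cA\to B$. After shrinking $B$, there is a regular function $\zeta$ on $B$ whose differential has no zero. We measure lengths on $B$ and on its coverings with $|d\zeta|$, and we write $d\lambda$ for the corresponding area form.

\subsection{Betti coordinates and heights}
Let $V$ be the local system with fibers $H_1(\cA_b,\Z)$, and let $E=\operatorname{Lie}(\cA/B)$. As real vector bundles $E=V_\R$. Hence $\cA=V_\R/V$ is a flat bundle of real tori.

A local symplectic basis of $V$ gives $\cA=\C^g/(\Z^g+\tau\Z^g)$, where $\tau$ is a symmetric holomorphic matrix and $Y=\im\tau$ is positive definite. The Hodge norm on $E$ is $\|z\|^2={}^t\bar z\,Y^{-1}z$. For $x\in\cA$ we denote by $\|x\|$ the distance from $x$ to the origin of its fiber.

Write $z=\alpha+\tau\beta$ with $\alpha,\beta\in\R^g$. These are the flat, or Betti, coordinates. The \emph{Betti form} is the semipositive $(1,1)$-form on $\cA$ given by
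\begin{equation}\label{eq:betti}
\omega=\frac{\sqrt{-1}}2\;{}^t(dz-d\tau\,\beta)\wedge Y^{-1}\,\overline{(dz-d\tau\,\beta)}
=\ddc Q,\qquad Q(z)={}^t(\im z)\,Y^{-1}(\im z);
\end{equation}
see \cite[\S2]{CGHX}.

Let $P\in A(K')$, where $[K':K]=D<\infty$, and let $B'\to B$ be the normalization of $B$ in $K'$. Then $P$ defines a holomorphic map $s:B'\to\cA$ over $B$. Its derivative for the flat connection is $d\alpha+\tau\,d\beta=dz-d\tau\,\beta$, which has type $(1,0)$. So it has the same Hodge norm $e_s$ on all unit tangent vectors at a given point, and $s^*\omega=e_s^2\,d\lambda$.

The N\'eron--Tate height is the normalized integral of the Betti form (see \cite{GV}, and \cite{CDMZ} for elliptic schemes). That is, there is a constant $c_0>0$, independent of $P$ and $K'$, such that
\begin{equation}\label{eq:height}
\int_B\av{e_s^2}\,d\lambda=\frac1D\int_{B'}s^*\omega=c_0\,\hh(P).
\end{equation}

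\subsection{The curvature identity}
Identify $E$, as a smooth bundle, with the summand $V^{-1,0}$ of the Hodge decomposition $V_\C=V^{-1,0}\oplus V^{0,-1}$. A nowhere vanishing local section $F$ of $E$ then gives a section $[F]$ of the flat bundle $\mathbb P(V_\C)$ of lines in $V_\C$. We give the fibers of this bundle the Fubini--Study metric of the Hodge norm. The next lemma is a form of Griffiths' curvature formula; compare \cite[\S7]{Sch} and \cite{Zuo}.

\begin{lem}\label{lem:curv}
Let $F$ be a holomorphic section of $E$ without zeros. The derivative of $[F]$ for the flat connection has the same norm $\kappa$ on all unit tangent vectors at a given point, and
\[
\ddc\log\|F\|^2=2\kappa^2\,d\lambda .
\]
\end{lem}

\begin{proof}
Write the flat connection as $\nabla=D'+D''+\theta+\theta^*$, where $D'+D''$ is the Chern connection of the Hodge bundles and $\theta:V^{0,-1}\to V^{-1,0}\otimes\Omega^1_B$ is the Higgs field. We have $D''F=0$ and $\theta F=0$. So $\nabla F=D'F+\theta^*F$, and these two terms lie in orthogonal summands. Therefore
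\[
\kappa^2=\frac{\|(D'_{\zeta}F)^\perp\|^2+\|\theta^*_{\bar\zeta}F\|^2}{\|F\|^2},
\]
where $\perp$ denotes the component orthogonal to $F$. The curvature formula for $E$ reads $\partial_\zeta\partial_{\bar\zeta}\|F\|^2=\|D'_\zeta F\|^2+\|\theta^*_{\bar\zeta}F\|^2$. It follows that $\partial_\zeta\partial_{\bar\zeta}\log\|F\|^2=\kappa^2$.
\end{proof}

Let $s$ be attached to a point $P\ne0$. Where $\|s\|$ is less than half the length of the shortest nonzero period, $s$ has a unique lift $F_s$ to $E$ with $\|F_s\|=\|s\|$. This lift is holomorphic, and it has finitely many zeros since $P\neq0$. We write $\kappa_s$ for the function which Lemma~\ref{lem:curv} attaches to it.

\subsection{Monodromy}
Fix $o\in B$. Let $\Gamma=\pi_1(B,o)$ and let $\rho:\Gamma\to\mathrm{GL}(V_o)$ be the monodromy representation. Let $\mathbf G\subset\mathrm{GL}(V_{o,\C})$ be the Zariski closure of $\rho(\Gamma)$, and let $\mathbf G^0$ be its identity component.

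\begin{thm}[Deligne {\cite[\S4]{Del}}]\label{thm:del}
The group $\mathbf G^0$ is semisimple. If $A$ has no isotrivial factor, then $\mathbf G^0$ fixes no nonzero vector of $V_{o,\C}$.
\end{thm}

A connected semisimple group has no nontrivial character. So in our situation $\mathbf G^0$ leaves no line of $V_{o,\C}$ invariant.

\section{Concentration of small points via monodromy}\label{sec:mon}

We keep the hypotheses of Theorem~\ref{thm:C}, and we let $w$ be a law for $\Gal(L/M)$.

\subsection{Words with large monodromy}
Let $\Gamma_M$ be the kernel of $\Gamma\to\Gal(M/K)$. Let $W$ be the subgroup generated by the elements $w(x_1,\dots,x_n)$ with $x_i\in\Gamma_M$. It is normal in $\Gamma$.

\begin{lem}\label{lem:words}
There are $u_1,\dots,u_l\in W$ and an integer $N\ge1$ such that
\begin{enumerate}
\item no line of $V_{o,\C}$ is invariant under all the $\rho(u_j)$;
\item every point of the torus $\cA_o$ which is fixed by all the $\rho(u_j)$ is killed by $N$.
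\end{enumerate}
\end{lem}

\begin{proof}
We first show that $\Gamma/W$ contains no non-abelian free group. Suppose that $\Phi$ is one. Its intersection with $\Gamma_M/W$ is free and satisfies $w$, so it is cyclic. It is also normal in $\Phi$, so it is trivial. Then $\Phi$ embeds in $\Gamma/\Gamma_M$, contrary to hypothesis.

The Zariski closure $\mathbf N$ of $\rho(W)$ is normal in $\mathbf G$. The image of $\Gamma$ in the linear algebraic group $\mathbf G/\mathbf N$ is Zariski dense. It is a quotient of $\Gamma/W$, so it has no non-abelian free subgroup either. By the Tits alternative \cite{Tits} it is virtually solvable. The identity component of $\mathbf G/\mathbf N$ is thus both solvable and semisimple, hence trivial. So $\mathbf N\supset\mathbf G^0$, and $\rho(W)$ has no invariant line.

The fixed loci of the elements of $\rho(W)$ in $\mathbb P(V_{o,\C})$ are Zariski closed. Hence finitely many of them already have empty intersection, which gives (1). The common fixed points of the $\rho(u_j)$ in $\cA_o$ form a closed subgroup, whose Lie algebra is zero by (1). This subgroup is finite, which gives (2).
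\end{proof}

\subsection{Moving the paths}\label{ss:paths}
The coverings that we consider may be branched anywhere. To deal with this we translate our paths at random.

Let $\gamma$ be a piecewise smooth path in $B$. For small $t\in\C$ there is a unique path $\gamma^t$ close to $\gamma$ with $\zeta\circ\gamma^t=\zeta\circ\gamma+t$. This operation takes loops to loops and commutes with concatenation. Fix $\epsilon>0$ such that the paths $\gamma^t$ with $|t|\le\epsilon$ are defined, and let $Z\subset B$ be a compact set containing them all.

Let $B'\to B$ be a finite covering. For almost every $t$ the path $\gamma^t$ avoids any given finite set, and in particular the branch points. Choose $t$ uniformly in the disc $|t|<\epsilon$, and then choose uniformly one of the lifts of $\gamma^t$ to $B'$. We call the result $\tilde\gamma$ a \emph{random lift} of $\gamma$.

At each value of the parameter, the lifts of $\gamma^t$ pass once through every point of the fiber. Fubini's theorem and the Cauchy--Schwarz inequality therefore give, for every Borel function $\varphi\ge0$ on $B'$,
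\begin{equation}\label{eq:fubini}
\mathbb E\int_{\tilde\gamma}\varphi\,|d\zeta|\ \le\ \frac{\operatorname{length}(\gamma)}{\pi\epsilon^2}\int_Z\av\varphi\,d\lambda\ \lesssim\ \Big(\int_Z\av{\varphi^2}\,d\lambda\Big)^{1/2}.
\end{equation}
The implied constant does not depend on the covering.

Parallel transport along a part of $\gamma^t$ distorts the Hodge norm by a bounded factor. Let $b'$ be the initial point of $\tilde\gamma$, let $b''$ be any later point on it, and let $T$ be the parallel transport from $b'$ to $b''$. For $s$ as in Section~\ref{sec:rec} we get
\begin{equation}\label{eq:transport}
\operatorname{dist}\big(s(b''),Ts(b')\big)\lesssim\int_{\tilde\gamma}e_s\,|d\zeta|,
\qquad
\|s(b'')\|\lesssim\|s(b')\|+\int_{\tilde\gamma}e_s\,|d\zeta| .
\end{equation}

Since $B$ is affine, $\Gamma$ is free. Fix piecewise smooth loops $\gamma_1,\dots,\gamma_k$ representing a free basis. Write each $u_j$ as a word in this basis, and denote again by $u_j$ the corresponding concatenation of the loops $\gamma_i^{\pm1}$. We use the same $\epsilon$ for all these loops, and we identify the fibers over the disc $|\zeta-\zeta(o)|<\epsilon$ by parallel transport. We take the random lifts $\tilde u_1,\dots,\tilde u_l$ with the same $t$ and the same initial point.

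\begin{lem}\label{lem:closed}
Let $K'\subset L$ be a finite Galois extension of $K$, and let $B'\to B$ be the corresponding covering. Then the random lifts $\tilde u_j$ are almost surely closed.
\end{lem}

\begin{proof}
Suppose that the loops $\gamma_i^t$ avoid the branch points. Their monodromies are elements of $\Gal(K'/K)$. Since $\Gamma$ is free, they define a homomorphism $\sigma:\Gamma\to\Gal(K'/K)$, and the monodromy of $u_j^t$ is $\sigma(u_j)$.

The extension $K'\cap M$ is unramified over $B$, so its monodromy along a loop depends only on the homotopy class of that loop in $B$. Hence $\sigma(\Gamma_M)\subset\Gal(K'/K'\cap M)$. This last group is a quotient of $\Gal(L/M)$, so it satisfies $w$. Thus $\sigma(W)=1$.
\end{proof}

\subsection{Concentration near the zero section}

\begin{prop}\label{prop:conc}
Let $P_n\in A(L)$ be points with $\hh(P_n)\to0$. Let $B_n\to B$ be the covering attached to a finite Galois subextension of $L/K$ over which $P_n$ is defined. Let $s_n:B_n\to\cA$ be the map attached to $NP_n$. Then
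\begin{equation}\label{eq:conc}
\int_Z\av{\|s_n\|}\,d\lambda\longrightarrow0\qquad\text{for every compact set }Z\subset B .
\end{equation}
\end{prop}

\begin{proof}
Let $x_n\in\cA_o$ be the value of $P_n$ at the common initial point of the random lifts $\tilde u_j$. These lifts are closed by Lemma~\ref{lem:closed}. So \eqref{eq:transport}, \eqref{eq:fubini} and \eqref{eq:height} give
\[
\mathbb E\,\operatorname{dist}\big(x_n,\rho(u_j)x_n\big)\lesssim\hh(P_n)^{1/2}\longrightarrow0\qquad(1\le j\le l).
\]
By Lemma~\ref{lem:words}(2) and the compactness of $\cA_o$, it follows that $\|Nx_n\|\to0$ in probability. As $\|Nx_n\|$ is bounded, \eqref{eq:conc} holds over a disc around $o$.

Now let $b\in B$, and choose a path $\gamma$ from $o$ to $b$. Apply the second inequality of \eqref{eq:transport} to $s_n$ along a random lift of $\gamma$, with a smaller $\epsilon$ if necessary, and take expectations. Since $\hh(NP_n)\to0$, we obtain \eqref{eq:conc} over a disc around $b$. Finitely many such discs cover $Z$.
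\end{proof}

\section{Flatness of directions via a curvature inequality}\label{sec:curv}

In this section we prove the following statement, in which Galois groups play no role.

\begin{prop}\label{prop:flat}
Let $s_n:B_n\to\cA$ be the maps attached to a sequence of nonzero points of $A(\bar K)$ whose heights tend to $0$, and assume \eqref{eq:conc}. For every compact set $Z\subset B$ and every $\varepsilon>0$ there is $r>0$, less than half the length of every nonzero period over $Z$, such that
\[
\limsup_{n\to\infty}\int_Z\av{\one_{\{\|s_n\|<r\}}\,\kappa_{s_n}^2}\,d\lambda\le\varepsilon .
\]
\end{prop}

We will integrate Lemma~\ref{lem:curv} against a cutoff function. To control the boundary term at the punctures we need a suitable potential there.

\subsection{A potential near a degenerate fiber}
Fix $p\in\bar B\setminus B$ and a local coordinate $q$ at $p$. Put $y=-\frac1{2\pi}\log|q|$. We work over a punctured disc $\Delta^*=\{y>y_0\}$, where $y_0\ge1$ is large.

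\begin{lem}\label{lem:cusp}
There are constants $C_1$ and $m_0$ with the following property. For every $m\ge m_0$ there is a function $v_m:\cA|_{\Delta^*}\to[-\infty,\infty)$, finite and continuous off the zero section, such that
\begin{enumerate}
\item $v_m$ is $m\omega$-plurisubharmonic, so that $\ddc v_m\ge-m\omega$;
\item $v_m\le C_1+C_1y/m$;
\item $\big|v_m(x)-\log\|x\|^2\big|\le\log y+C_1$ for all nonzero $x$ in some neighborhood of the zero section.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $|\cdot|$ is the Euclidean norm, and the constants do not depend on $m$ or $q$.

\emph{Step 1: the period matrix.}
The local monodromy is unipotent. So we may choose the symplectic basis in such a way that its first $g$ vectors are invariant and
\[
\tau=\frac{\log q}{2\pi\sqrt{-1}}\,S+\tau_0(q).
\]
Here $S$ is an integral, symmetric, positive semidefinite matrix, and $\tau_0$ is holomorphic at $q=0$. This is the nilpotent orbit theorem in weight one \cite{Sch}. The coordinate $z$ trivializes $E$ over $\Delta^*$, and $Y=yS+O(1)$ is single-valued.

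For $a\in\R^g\setminus\{0\}$, the function ${}^taYa$ is positive and harmonic. By the minimum principle on a punctured disc, $Y\ge cI$ on $\Delta^*$ for some $c>0$.

For $n\in\Z^g$ the vector $Sn$ is integral, so $|Sn|\le|Sn|^2\lesssim{}^tnSn$. Also $yS\le Y+O(1)\lesssim Y$. Hence
\begin{equation}\label{eq:Yn}
|Yn|\lesssim y\,{}^tnSn+|n|^2\lesssim{}^tnYn\qquad(n\in\Z^g).
\end{equation}

\emph{Step 2: a function on $E$.}
With $Q$ as in \eqref{eq:betti}, put
\[
G(z)=\log\sum_{i=1}^g\big|e^{2\pi\sqrt{-1}\,z_i}-1\big|^2-m\,Q(z).
\]
This function is $\Z^g$-periodic, and it is $m\omega$-plurisubharmonic by \eqref{eq:betti}. Since $|\im z|^2\lesssim y\,Q(z)$, we have
\begin{equation}\label{eq:Gup}
G(z)\le\log(4g)+4\pi|\im z|-mQ(z)\le C_1+C_1y/m .
\end{equation}

For $x\in\cA|_{\Delta^*}$, let $\tilde v(x)$ be the maximum of $G(z)$ over all lifts $z$ of $x$. By the first inequality in \eqref{eq:Gup}, only finitely many classes of lifts modulo $\Z^g$ compete locally. So $\tilde v$ is continuous and $m\omega$-plurisubharmonic. It has no pole along the zero section, and we now restore that pole.

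\emph{Step 3: gluing.}
Put $r_0=\min(c/4,1/10)$. A point of $\cA|_{\Delta^*}$ has at most one lift with $|z|\le r_0$. We claim that, for large $m$, we have $\tilde v(x)=G(z)$ whenever $x$ has a lift $z$ with $r_0/2\le|z|\le r_0$.

For such a lift, $Q(z)\le r_0^2/c\le c/16$. Hence
\[
G(z)\ge-C-mc/16 .
\]
Any lift which is not congruent to $z$ modulo $\Z^g$ is of the form $z'=z+n'+\tau n$ with $n',n\in\Z^g$ and $n\ne0$. We have ${}^tnYn\ge c|n|\ge c$, and therefore
\[
Q(z')=Q(z)+2\,{}^tn\im z+{}^tnYn\ \ge\ {}^tnYn-\tfrac c2|n|\ \ge\ \tfrac12\,{}^tnYn .
\]
By \eqref{eq:Yn} we also have $|\im z'|\lesssim{}^tnYn$. For large $m$, the first inequality in \eqref{eq:Gup} now gives
\[
G(z')\le C+(C-m/2)\,{}^tnYn\le C-mc/4 .
\]
This is less than $G(z)$ once $m$ is large, which proves the claim.

Define $v_m(x)=G(z)$ if $x$ has a lift with $|z|<r_0$, and $v_m(x)=\tilde v(x)$ otherwise. By the claim the two formulas agree on a collar, so (1) holds. Property (2) is \eqref{eq:Gup}. Near the zero section we have $mQ(z)\le1$ and $\|x\|=\|z\|$, so that $v_m(x)=\log|z|^2+O(1)$. Since $|z|^2/y\lesssim\|z\|^2\lesssim|z|^2$, property (3) follows after enlarging $C_1$.
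\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}
Put $a_n=\int_B\av{e_{s_n}^2}\,d\lambda$. By \eqref{eq:height}, $a_n\to0$. We fix large numbers $m$ and $R$, to be chosen at the end. Throughout the proof, $o(1)$ refers to $n\to\infty$ with $m$ and $R$ fixed.

Choose a smooth nonincreasing function $\phi_0$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $\phi$ be the function on $B$ which equals $\phi_0(y/R)$ on the punctured disc $\Delta^*$ around each puncture and equals $1$ elsewhere. It has compact support. We take $R>y_0$ so large that $\phi=1$ on $Z$. The form $\ddc\phi$ is supported in the annuli $\{R\le y\le2R\}$, and
\begin{equation}\label{eq:phi}
\int_B|\ddc\phi|\lesssim 1/R .
\end{equation}

\emph{Step 1: the interior inequality.}
Choose $r>0$ such that all nonzero periods over a neighborhood of the support of $\phi$ have length greater than $6r$. Let $\chi:\R\to\R$ be smooth and nondecreasing, equal to the identity on $(-\infty,\log r^2]$ and constant on $[\log4r^2,\infty)$. Put $u(x)=\chi(\log\|x\|^2)$.

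Let $s$ be one of the $s_n$. Where $\|s\|>2r$, the function $u\circ s$ is constant. Where $0<\|s\|<3r$, put $f=\log\|F_s\|^2$. Lemma~\ref{lem:curv} gives
\[
\ddc(u\circ s)=2\chi'(f)\,\kappa_s^2\,d\lambda+\chi''(f)\sqrt{-1}\,\partial f\wedge\bar\partial f .
\]
The last term is supported where $r\le\|s\|\le2r$. There $f$ is the composite of $s$ with a fixed smooth function on a compact part of $\cA$, so $|df|\le C_R(1+e_s)$. The zeros of $s$ contribute positive point masses. Hence, as currents over a neighborhood of the support of $\phi$,
\[
\ddc(u\circ s)\ge\Big(2\cdot\one_{\{\|s\|<r\}}\kappa_s^2-C'_R\,\one_{\{\|s\|\ge r\}}(1+e_s^2)\Big)d\lambda .
\]

We pair this inequality with the pullback of $\phi$ and divide by the degree of $B_n\to B$. The negative term contributes $o(1)$, by \eqref{eq:conc}, Markov's inequality and $a_n\to0$. Therefore
\begin{equation}\label{eq:interior}
2\int_Z\av{\one_{\{\|s_n\|<r\}}\kappa_{s_n}^2}\,d\lambda\le\int_B\av{u\circ s_n}\,\ddc\phi+o(1).
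\end{equation}
It remains to bound the contribution of each puncture to the right-hand side.

\emph{Step 2: changing the potential.}
Consider $u-v_m$ over the compact annulus $\{R\le y\le2R\}$. By Lemma~\ref{lem:cusp}, its absolute value is at most $\log(2R)+C_1$ on a neighborhood of the zero section. Elsewhere it is bounded by a constant depending on $m$ and $R$. By \eqref{eq:conc}, the normalized measure of the set where $s_n$ lies outside that neighborhood tends to $0$. Together with \eqref{eq:phi}, this gives
\begin{equation}\label{eq:change}
\int_{\Delta^*}\av{u\circ s_n}\,\ddc\phi\le\int_{\Delta^*}\av{v_m\circ s_n}\,\ddc\phi+C\,\frac{\log R}{R}+o(1),
\end{equation}
with $C$ independent of $m$ and $R$.

\emph{Step 3: the flux at the puncture.}
Let $J_n(y)$ be the mean value of $\av{v_m\circ s_n}$ on the circle $|q|=e^{-2\pi y}$. Since $s_n$ is not identically zero, $v_m\circ s_n$ is locally integrable, and Lemma~\ref{lem:cusp}(1) gives
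\[
\ddc\av{v_m\circ s_n}\ge-m\av{e_{s_n}^2}\,d\lambda .
\]
Thus $J_n''\ge-\nu_n$ in the sense of distributions, where $\nu_n$ is a positive measure on $(y_0,\infty)$ of total mass at most $2ma_n$. It follows that $J_n'(y')\ge J_n'(y)-2ma_n$ for almost all $y<y'$.

On the other hand, $J_n(y)\le C_1+C_1y/m$ for all $y>y_0$, by Lemma~\ref{lem:cusp}(2). Integrating the previous inequality in $y'$ and letting $y'\to\infty$, we get
\[
J_n'(y)\le C_1/m+2ma_n\qquad\text{for almost all }y>y_0 .
\]
As a function of $y$, the cutoff $\phi$ decreases from $1$ to $0$. Hence
\begin{equation}\label{eq:flux}
\int_{\Delta^*}\av{v_m\circ s_n}\,\ddc\phi=\frac12\int J_n\,\phi''\,dy=-\frac12\int J_n'\,\phi'\,dy\le\frac{C_1}{2m}+o(1).
\end{equation}

We now sum \eqref{eq:change} and \eqref{eq:flux} over the finitely many punctures and insert the result in \eqref{eq:interior}. This gives
\[
\limsup_{n\to\infty}\int_Z\av{\one_{\{\|s_n\|<r\}}\kappa_{s_n}^2}\,d\lambda\le C\Big(\frac1m+\frac{\log R}R\Big),
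\]
with $C$ independent of $m$ and $R$. The right-hand side is at most $\varepsilon$ when $m$ and $R$ are large. \qed

\section{The strong Bogomolov property}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:C}]
It suffices to prove Theorem~\ref{thm:C}. Let $u_1,\dots,u_l$ and $N$ be given by Lemma~\ref{lem:words}. By part (1) of that lemma and compactness, there is $\delta_0>0$ such that
\begin{equation}\label{eq:gap}
\sum_{j=1}^l\operatorname{dist}\big(\ell,\rho(u_j)\ell\big)\ge\delta_0\qquad\text{for all }\ell\in\mathbb P(V_{o,\C}).
\end{equation}

Suppose that the theorem is false. Since $A[N]$ is finite, there are points $P_n\in A(L)$ with $\hh(P_n)\to0$ and $NP_n\ne0$. Let $s_n:B_n\to\cA$ be the map attached to $NP_n$, as in Proposition~\ref{prop:conc}. These maps satisfy \eqref{eq:conc}.

Let $Z$ be a compact set containing all the loops $u_j^t$ of Subsection~\ref{ss:paths}. Let $\varepsilon>0$, and let $r$ be given by Proposition~\ref{prop:flat}. Consider the random lifts $\tilde u_j$ to $B_n$, with common initial point $b'$. Let $\mathcal E_n$ be the event that all of them are closed and that $0<\|s_n\|<r$ along each of them.

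The probability of $\mathcal E_n$ tends to $1$. Indeed, the lifts are almost surely closed by Lemma~\ref{lem:closed}, and they almost surely avoid the finitely many zeros of $s_n$. Moreover $\mathbb E\max_{\tilde u_j}\|s_n\|\to0$, by \eqref{eq:transport}, \eqref{eq:fubini}, \eqref{eq:height} and \eqref{eq:conc}.

On the event $\mathcal E_n$, the line $[F_{s_n}]$ is defined along each $\tilde u_j$. It returns to its initial value $\ell_n=[F_{s_n}(b')]$, because the lift is closed. By Lemma~\ref{lem:curv}, its speed with respect to the flat connection is $\kappa_{s_n}$. Comparing with parallel transport as in \eqref{eq:transport}, we find that on $\mathcal E_n$
\[
\operatorname{dist}\big(\ell_n,\rho(u_j)\ell_n\big)\lesssim\int_{\tilde u_j}\one_{\{\|s_n\|<r\}}\,\kappa_{s_n}\,|d\zeta| .
\]
We sum over $j$ and take expectations. By \eqref{eq:gap} and \eqref{eq:fubini},
\[
\delta_0\cdot\operatorname{Prob}(\mathcal E_n)\le C_2\Big(\int_Z\av{\one_{\{\|s_n\|<r\}}\kappa_{s_n}^2}\,d\lambda\Big)^{1/2}.
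\]
The constant $C_2$ depends only on $\cA$ and on the loops $u_j^t$, and not on $\varepsilon$, $r$ or $n$. Letting $n\to\infty$, Proposition~\ref{prop:flat} gives $\delta_0\le C_2\sqrt\varepsilon$. Since $\varepsilon$ is arbitrary, this is a contradiction.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:A} and Corollary~\ref{cor:B} hold with $\C$ replaced by any algebraically closed field $k$ of characteristic zero. A counterexample involves only countably many points, so it is defined over a countable algebraically closed subfield of $k$. Such a field embeds in $\C$. Heights, Galois groups and the absence of isotrivial factors are unchanged by extensions of algebraically closed constant fields.
\end{rmk}

\begin{rmk}\label{rmk:sharp}
(1) If $A$ has an isotrivial factor, then Theorem~\ref{thm:A} fails for a suitable $L$. Choose a finite Galois extension $K_1/K$, of degree $d$, over which there is a homomorphism $A_0\to A$ with finite kernel from a constant abelian variety $A_0$, and over which $A_0$ has a nonconstant point $P$. The torsion of $A_0$ is constant, so all division points of $P$ are defined over $K_1^{\rm ab}$. They give non-torsion points of $A(K_1^{\rm ab})$ whose heights tend to $0$. But $\Gal(K_1^{\rm ab}/K)$ satisfies the law $[x^d,y^d]$.

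(2) Theorem~\ref{thm:A} fails for pro-$2$ extensions. Suppose that $A[2]\subset A(K)$ and that $P\in A(K)$ is not torsion. The points $P'$ with $2^nP'=P$ for some $n$ generate a pro-$2$ extension of $K$, and their heights $4^{-n}\hh(P)$ tend to $0$. So the gap over the maximal solvable extension of derived length $r$ tends to $0$ as $r\to\infty$.
\end{rmk}

\end{document}
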